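# Smooth taut foliations on links of normal surface singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Némethi proved that the link of a normal complex surface singularity carries a co-oriented $C^0$ taut foliation if and only if the singularity is not rational. We determine exactly when the foliation can be chosen smooth. The only non-rational exceptions are the minimally elliptic singularities whose link is a rational homology sphere and whose resolution graph has at least two nodes. These answer a question of Boyer and Clay in the negative.

## 1. Introduction

All foliations have codimension one and are co-oriented. A foliation is *taut* if every leaf meets a closed transversal. Let $(X,o)$ be a normal complex surface singularity, $M$ its link, and $\Gamma$ the graph of its minimal good resolution. A *node* is a vertex of valency at least three.

**Known results.** Némethi [N1], using [BC1, HRRW], proved that the following are equivalent: $(X,o)$ is not rational; $M$ is not an L-space; $\pi_1M$ is left-orderable; $M$ has a $C^0$ taut foliation. Zemke [Z] has since strengthened the Floer-theoretic part by identifying lattice homology with Heegaard Floer homology for plumbing trees.

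Smooth foliations were known in special cases. A graph manifold rational homology sphere with a $C^0$ taut foliation has a smooth one if it is Seifert fibred [EHN, JN, Na], if it is an integral homology sphere [BB, BC1], or if its gluing maps are generic [BC1]. In general, Boyer and Clay [BC2] obtained smooth foliations on pieces, with matching boundary slopes. They asked whether a smooth taut foliation always exists [BC1, Question 1.13]. Graph manifolds with $b_1>0$ for which this fails were found in [BNR].

**The new result.** Recall that *minimally elliptic* means Gorenstein of geometric genus one. Like rationality, this can be read from $\Gamma$ [L]. Say that $(X,o)$ is of **type (E)** if it is minimally elliptic, $b_1(M)=0$, and $\Gamma$ has at least two nodes.

**Theorem.** *For every normal surface singularity the following are equivalent:*

1. *$M$ has a $C^\infty$ taut foliation;*
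2. *$M$ has a $C^3$ taut foliation;*
3. *$(X,o)$ is neither rational nor of type (E).*

Thus "$C^0$" in Némethi's theorem can be replaced by "$C^\infty$" precisely outside type (E). We do not decide whether links of type (E) have taut foliations of class $C^1$ or $C^2$.

For examples of type (E), take a chain of $n\ge2$ vertices of weight $-2$. Attach two further vertices to each end, with weights at most $-2$ and not all $-2$. The fundamental cycle is $2$ on the chain and $1$ elsewhere, and it is anticanonical. The weights $-2,-2,-2,-3$ are realized by the hypersurfaces below [L].

**Corollary.** *Infinitely many graph manifold rational homology spheres have a $C^0$ taut foliation but no $C^3$ taut foliation. The links of*
$$z^2=(y+x^3)(y^2+x^{n+5}),\qquad n\ge2,$$
*are examples.*

**Method and credits.** In §3 we build a foliation directly from a cycle on the resolution. It is smooth except along finitely many curves, much as in [BC2]. Outside type (E) we create genus in the leaves, and remove these curves by the classical device of inserting commutators as holonomy (see [Ga]).

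In §4 we show that a $C^3$ taut foliation on a link of type (E) would be transversely projective, which is impossible. The model for this is Ghys's rigidity theorem [Gh] for Anosov foliations such as those of [HT]. For related sums of Schwarzian derivatives see [FK]. The descent in Lemma 4.2 adapts an idea of [Na, CW].

## 2. Preliminaries

Except in §3.1 we assume $b_1(M)=0$. Then $\Gamma$ is a tree of rational curves $E_v$, with valencies $\delta_v$ and $E_v^2=-b_v$.

**Cycles.** Put $E=\sum E_v$. Define $K$ by $(K+E_v,E_v)=-2$, and put $\chi(l)=-(l,l+K)/2$. Then
$$\chi(l+E_v)=\chi(l)+1-(l,E_v).$$
A real cycle $l$ is *antinef* if $(l,E_v)\le0$ for all $v$. A nonzero antinef cycle has positive coefficients. The fundamental cycle $Z$ is the least nonzero integral antinef cycle.

The singularity is rational if and only if $\chi(Z)\ge1$ [A]. By [L], it is minimally elliptic if and only if $Z=-K$ on the minimal resolution, and then $\chi(l)\ge1$ for all integral $0<l<Z$. For type (E) the minimal resolution is good [L, Proposition 3.5].

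The *core* of $\Gamma$ is the smallest subtree containing all nodes. Its complement consists of chains, called *legs*, whose weights are at most $-2$. For a leg $w_1,\dots,w_s$ attached to $v$ at $w_1$, write $\alpha/\omega=[b_{w_1},\dots,b_{w_s}]$ for the negative continued fraction. Thus $\alpha\ge2$. If $t_i$ is the determinant of the chain $w_{i+1},\dots,w_s$, with $t_s=1$, then every cycle satisfies
$$\sum_i t_i\,(l,E_{w_i})=\omega l_v-\alpha l_{w_1}.\tag{2.1}$$

**Pieces.** The link is a union of circle bundles $M_v$ over planar surfaces, glued along one torus for each edge. We have
$$\pi_1M_v=\langle h_v,x_1,\dots,x_{\delta_v}\mid h_v\text{ central},\ x_1\cdots x_{\delta_v}=h_v^{b_v}\rangle,$$
where $h_v$ is the fibre and $x_i$ is the fibre of the $i$-th neighbour.

A node together with its legs gives a Seifert piece $N_v$. Its group $H_v$ has the additional relations $x_i^{\alpha_i}=h_v^{\omega_i}$ for the legs. Put $G_v=H_v/\langle h_v\rangle$. The tori of core edges are incompressible, and cutting once along each chain between two nodes gives the JSJ decomposition [Ne].

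**Quoted results.** We use standard facts about rotation numbers and minimal sets on the circle, and Hölder's theorem that a group acting freely on a line or circle is abelian. We also use the following.

**(Q1)** Let $r_i=\omega_i/\alpha_i$ be reduced fractions with $\sum r_i<b$. The group
$$\langle h,x_i\mid h\text{ central},\ \textstyle\prod x_i=h^b,\ x_i^{\alpha_i}=h^{\omega_i}\rangle$$
is the group of a singularity link. The singularity is rational if $\sum\lceil jr_i\rceil\le bj+1$ for all $j\ge0$ [P]. In that case every homomorphism from the group to $\mathrm{Homeo}_+(\mathbb R)$ is trivial [N1, BRW].

**(Q2)** In a closed oriented 3-manifold, a leaf meeting no closed transversal belongs to a family of torus leaves which bounds a submanifold [Go].

**(Q3)** Every compactly supported $C^\infty$ diffeomorphism of an open interval is a product of two commutators of such diffeomorphisms [BIP].

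**(Q4)** Let $\mathcal F$ be a taut foliation of a non-geometric graph manifold rational homology sphere whose pieces fibre over planar orbifolds. After an isotopy, $\mathcal F$ meets each JSJ torus transversely in the suspension of a circle homeomorphism, and so determines a slope there. If at most one boundary slope of a piece is the fibre slope, then on that piece $\mathcal F$ is *horizontal*, that is, isotopic to a foliation transverse to the fibres. This is due to Brittenham, Naimi and Roberts [Br, BNR, BR]; see also [BC1, §6] and [BC2, §2].

**(Q5)** (Duminy) An exceptional minimal set of a $C^2$ foliation of a closed manifold contains a leaf with infinitely many ends [CC].

The implication (1)⇒(2) is trivial, and rational links have no taut foliation [N1]. It remains to prove (3)⇒(1) and to exclude $C^3$ foliations for type (E).

## 3. Construction of smooth foliations

Assume (3). A representation of the group of a Seifert piece in $\mathrm{Diff}^\infty_+(\mathbb R)$ which sends the fibre to a positive translation defines, by suspension, a smooth horizontal foliation. Write $\mathrm{sh}(t)$ for translation by $t$.

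### 3.1. The case $b_1(M)>0$

There is a nonseparating torus $T$: either the torus of an edge on a cycle of $\Gamma$, or a vertical torus over a nonseparating curve in some $E_v$. Cut along $T$, and let $n_v$ be the number of resulting boundary tori at $v$.

Let $I'$ be the intersection matrix with the cut edge, if any, deleted. It is negative definite and its graph is connected. Hence $I'\tau=-(n_v)_v$ has a positive solution.

Represent each $h_v$ by $\mathrm{sh}(\tau_v)$, the boundary generators of the two cut tori by $\mathrm{sh}(1)$, and all genus generators trivially. The suspensions glue to a smooth foliation. On each boundary torus it is defined by a linear form $\eta$.

On a collar with coordinate $r\ge0$, replace $\eta$ by $\lambda(r)\eta\pm(1-\lambda(r))\,dr$. Here $\lambda$ vanishes to infinite order at $0$, is positive for $r>0$, and equals $1$ at the inner end. Choose the signs so that the co-orientations match on regluing. The result is smooth, and its only compact leaf is $T$. It is taut by (Q2).

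From now on $b_1(M)=0$.

### 3.2. A cycle of translation numbers

Choose $C$ minimal among the integral cycles $C>0$ with $\chi(C)\le0$. If possible, choose it so that its support $\Gamma_0$ is not all of $\Gamma$. By minimality $\Gamma_0$ is connected. Nonzero reduced cycles and the cycles $2E_v$ have $\chi\ge1$. So $C$ is not reduced, and $\sum C_v\ge3$.

For $v\in\Gamma_0$ put $s_v=(C+K,E_v)$. The inequality $\chi(C-E_v)\ge1$ gives $s_v\ge-\chi(C)\ge0$. Since $\sum C_vs_v=-2\chi(C)$, all $s_v$ vanish. Thus $A=C-E$ satisfies
$$(A,E_v)=2-\delta_v\quad(v\in\Gamma_0),\qquad A_v=-1\quad(v\notin\Gamma_0).\tag{3.1}$$

Let $\tau$ be the least real antinef cycle with $\tau\ge A$. It exists because these cycles are closed under infima. Some $A_v$ is positive, so all $\tau_v$ are positive. Put $\theta=\tau-A$, and call $v$ *tight* if $\theta_v=0$.

By minimality, $(\tau,E_v)=0$ at every non-tight vertex. Hence tight vertices exist and $\tau$ is rational. A tight vertex $v$ lies in $\Gamma_0$ and satisfies
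$$\sum_{w\sim v}\theta_w=\delta_v-2+(\tau,E_v)\le\delta_v-2.\tag{3.2}$$
So $\delta_v\ge2$, and if $\delta_v=2$ then both neighbours are tight. It follows that all tight vertices lie in the core.

### 3.3. Representations of the pieces

Let $\mathbb G=\widetilde{PSL}_2(\mathbb R)$ act on the universal cover $\mathbb R$ of $\mathbb{RP}^1=\mathbb R/\mathbb Z$. Its centre is generated by $z=\mathrm{sh}(1)$.

For $t\notin\mathbb Z$ let $\mathcal C(t)$ be the conjugacy class of $\mathrm{sh}(t)$. For $t\in\mathbb Z$ let it be the set of hyperbolic elements of translation number $t$. Then $\mathcal C(t+1)=z\,\mathcal C(t)$ and $\mathcal C(-t)=\mathcal C(t)^{-1}$.

For $y\in\mathcal C(\beta)$ with $0\le\beta<1$, multiplication in $SL_2(\mathbb R)$ gives
$$\tfrac12\operatorname{tr}(\mathrm{sh}(t)y)=p\cos\pi t-q\sin\pi t.\tag{3.3}$$
If $\beta>0$, the possible values are $p=\cos\pi\beta$ and $q\ge\sin\pi\beta$. If $\beta=0$, they are $p>1$ and $q\in\mathbb R$. For $0<t<1$ the product has translation number in $[0,2)$, so it lies in $\mathcal C(1)$ whenever (3.3) is less than $-1$.

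**Lemma 3.1.** *Let $a_1,\dots,a_n\in(0,1]$ have sum $s$. If $c=s$ or $1\le c\le s$, then $\mathcal C(c)\subset\mathcal C(a_1)\cdots\mathcal C(a_n)$.*

*Proof.* First we show that, for $\beta,\beta'\in[0,1)$,
$$\mathcal C(t)\subset\mathcal C(\beta')\,\mathcal C(\beta)\quad\text{if }\beta+\beta'\le t\le1.\tag{3.4}$$
If $\beta'>0$, vary $q$ in (3.3). For $\beta>0$ the product starts at $\mathrm{sh}(\beta+\beta')$, and its trace decreases continuously to $-\infty$. For $\beta=0$ its trace takes every real value, and its translation number stays in $[0,1]$. By symmetry this proves (3.4) unless $\beta=\beta'=0$.

In that case $t=0$ is clear, and $0<t<1$ follows by rearranging $\mathcal C(1)\subset\mathcal C(1-t)\mathcal C(0)$. For $t=1$ use the boundary holonomies of a suitably oriented hyperbolic pair of pants with arbitrary boundary lengths.

By (3.4) and products of translations, $\mathcal C(t+t')\subset\mathcal C(t)\mathcal C(t')$ for all real $t,t'$. Inverting (3.4) gives the lemma for $n=2$. For the induction step put $s'=s-a_n$. If $c-a_n=s'$ or $c-a_n\ge1$, use the additive inclusion. Otherwise apply the case $n=2$ to $\min(1,s')$ and $a_n$. ∎

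We now choose $\rho_v:\pi_1M_v\to\mathbb G$ with $\rho_v(h_v)=\mathrm{sh}(\tau_v)$. Subscripts $i$ refer to the neighbours of $v$.

If $v$ is not tight, put $\rho_v(x_i)=\mathrm{sh}(\tau_i)$. The relation holds because $(\tau,E_v)=0$.

If $v$ is tight, we require $\rho_v(x_i)$ to lie in $\mathcal C(\tau_i)$ for tight neighbours, and to be conjugate to $\mathrm{sh}(\tau_i)$ for the others. Put $n_i=\tau_i+1$ in the first case and $n_i=\lceil\tau_i\rceil$ in the second. Set
$$a_i=n_i-\tau_i\in[0,1],\qquad u_i=z^{n_i}\rho_v(x_i)^{-1},\qquad \nu=\sum n_i-b_v\tau_v.$$
We need $u_i=1$ when $a_i=0$, $u_i\in\mathcal C(a_i)$ otherwise, and
$$u_{\delta_v}\cdots u_1=z^\nu.\tag{3.5}$$
Since $n_i\ge A_i+1$, (3.1) gives $\nu\ge2$. Also $\sum a_i=\nu-(\tau,E_v)\ge\nu$. Choose $j$ with $a_j>0$, and apply Lemma 3.1 to the other nontrivial factors with $c=\nu-a_j$. This solves (3.5).

### 3.4. Seams and handles

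If an edge has a non-tight endpoint, the two foliations on its torus are fibrations by circles with the same co-oriented slope. We glue them smoothly.

Suppose both endpoints $v,w$ are tight. Translation number defines the same homomorphism on the torus group from both sides. Choose a basis $g,u$ with translation numbers $0$ and $d=\gcd(\tau_v,\tau_w)$.

On each side there is a simple closed transversal in the class $u$: take an immersed one and resolve its crossings. Its return map is induced by $g^{\pm1}$ on $\mathbb R/\langle u\rangle$. This map has $2d$ fixed points, alternately attracting and repelling. The two return maps are therefore conjugate by an orientation-preserving homeomorphism which is a diffeomorphism off the fixed points. We glue by its suspension. This preserves $g$ and $u$, so it is in the correct isotopy class.

We obtain a foliation $\mathcal F$ of $M$ which is smooth off finitely many closed curves in leaves, called *seams*. Near a seam, two smooth foliations are glued along transverse annuli with holonomy germs $f,f'$. The gluing is the suspension of a conjugacy $\varphi$ from $f$ to $f'$ which is a diffeomorphism off the fixed point $0$.

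A *handle* is a compact one-holed torus in a leaf, disjoint from the seams and with trivial holonomy. It has a neighbourhood foliated as a product.

**Lemma 3.2.** *Suppose a foliation of $M$ has $s\ge1$ seams and every leaf contains $(s+1)(n+2)$ disjoint handles. Then $M$ has a foliation with $s-1$ seams in which every leaf contains $n$ disjoint handles.*

*Proof.* Take a leaf containing a seam. The seams cut it into at most $s+1$ components. One of these contains $n+2$ handles and is adjacent to a seam $\gamma$.

Join these handles by bands to each other and to a short arc $a\subset\gamma$. This gives a compact surface $P$ of genus $n+2$, with connected boundary and trivial holonomy, which meets the seams only in $a\subset\partial P$. Thicken it to a thin product $P\times J$, with $a\times J$ in the gluing annulus. We may assume that it lies on the side with holonomy $f$.

Choose a diffeomorphism $\varphi_1$ equal to $\varphi$ outside a very small neighbourhood of $0$. Then $\psi=f^{-1}\varphi_1^{-1}f'\varphi_1$ is supported in a very small open interval $J'\subset J$. By (Q3) it is a product of two commutators supported in $J'$.

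Replace the product foliation on $P\times J$ by the suspension which assigns these commutators to two of the handles and is trivial on the other $n$. Arrange that the boundary foliation changes only in $a\times J'$. The holonomy on this side of the annulus becomes $f\psi=\varphi_1^{-1}f'\varphi_1$, so we can reglue smoothly using $\varphi_1$. The gluing changes only by an isotopy near $\gamma$.

A new leaf which meets $P\times J$ contains copies of the $n$ unused handles. Any other leaf avoids all the modifications and keeps its handles. ∎

The foliation $\mathcal F$ is assembled along tori from Seifert *blocks*, each foliated by the suspension of a representation in $\mathbb G$. Translation numbers agree on the tori. We allow further cuts along vertical tori. In any connected union of blocks, every leaf meets every fibre.

Some block has a holonomy group with no finite orbit on its fibre. Otherwise translation number would be a homomorphism on each block group, and these would combine to a nonzero homomorphism $\pi_1M\to\mathbb R$. Let $\Lambda$ be the unique minimal set of this circle action. It is perfect, and every orbit accumulates at each of its points.

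**Lemma 3.3.** *If a leaf through a point of $\Lambda$ contains a handle, then $M$ has a smooth taut foliation.*

*Proof.* Every leaf accumulates on that leaf, and so contains infinitely many parallel copies of the handle. Repeated use of Lemma 3.2 gives a smooth foliation with two disjoint handles in every leaf. It has no torus leaf, so it is taut by (Q2). ∎

**Lemma 3.4.** *If a torus $T$ between blocks is incompressible and foliated by circles, then $M$ has a smooth taut foliation.*

*Proof.* Write $M=Y\cup_TY'$ with $\Lambda\subset Y$. Uncountably many leaves of $\mathcal F|_Y$ meet $\Lambda$, so one of them, $L$, contains no seam. It accumulates on itself, so it meets $T$ in infinitely many circles.

Suppose some seam-free leaf $L'$ of $\mathcal F|_{Y'}$ meets $T$ in at least two circles. In each of $L$ and $L'$ choose a properly embedded arc joining two different boundary circles. Reglue $T$ by a diffeomorphism, isotopic to the identity and preserving the circle fibration, so that the arcs form a loop with trivial holonomy. This only prescribes germs at two points of the circle of leaves. The loop crosses a circle of $T$ exactly once, and that circle also has trivial holonomy. Together they give a handle, and Lemma 3.3 applies.

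Otherwise every seam-free leaf $L'$ of $\mathcal F|_{Y'}$ meets $T$ in exactly one circle. Such a leaf is compact, since accumulation on any leaf would produce infinitely many circles in $T$. Its holonomy fixes all but countably many nearby circles, so it is trivial. It is not a disc, because $T$ is incompressible. Hence it contains a handle. Reglue by a rotation that attaches $L'$ to $L$, and apply Lemma 3.3. ∎

### 3.5. Completion of the construction

If $\Gamma$ has only one node, there are no seams. Then $\mathcal F$ is smooth, and it is taut because every leaf meets a fibre.

If some core vertex is not tight, Lemma 3.4 applies to an adjacent core edge. So assume that there are at least two nodes and that the whole core is tight.

We claim that $\Gamma_0\neq\Gamma$. Suppose otherwise. A $(-1)$-vertex would be a node, and twice that vertex plus three of its neighbours would be a cycle with $\chi=0$ and proper support. By the choice of $C$ there is no such vertex. So the resolution is minimal and $C=-K$ is antinef. Then $Z\le C$ and $\chi(Z)\le0$, whence $Z=C=-K$. This is type (E), which we excluded.

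Thus some leg $w_1,\dots,w_s$, attached to a node $v$, is not contained in $\Gamma_0$. Put $k=\tau_v$ and $\delta=\delta_v$. By (2.1), every leg at $v$ has $\tau_i=k\omega_i/\alpha_i$. So
$$m_i=\alpha_i\theta_i=k\omega_i-\alpha_iA_i$$
is a positive integer. Give our leg the index $1$, and give some core neighbour the index $2$.

Let $w_{j+1}$ be the first vertex of the leg outside $\Gamma_0$. Then $(\theta,E_{w_l})=0$ for $l\le j$, and $\theta_v=0$. Hence $\theta_{w_{j+1}}=d_j\theta_1$, where $d_j<\alpha_1$ is the determinant of the chain $w_1,\dots,w_j$. Since $\theta_{w_{j+1}}=\tau_{w_{j+1}}+1>1$, we get $m_1\ge2$.

The representation $\rho_v$ factors through $H_v$, so we may treat $N_v$ as one block. Its base orbifold $B$ is hyperbolic, because by (3.2)
$$\chi^{\rm orb}(B)=2-\delta+\sum1/\alpha_i<2-\delta+\sum\theta_i\le0.$$
Let $\mathcal K$ be the kernel of the action of $G_v$ on $\mathbb R/k\mathbb Z$.

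**Lemma 3.5.** *We can choose $\rho_v$ so that $\mathcal K\ne1$.*

*Proof.* Suppose $d=\gcd(m_i,\alpha_i)>1$ for some leg. Then $x_i^{\alpha_i/d}$ has central image but is not central in $G_v$. A suitable commutator is a nontrivial element of $\mathcal K$.

So assume that all these gcds are $1$. Then all $a_i$ are positive, $a_1<1$ and $a_2=1$. The group $G_v$ is the free product of the cyclic groups $\langle x_i\rangle$, $i\ne2$. It suffices to make an element of infinite order elliptic with rational translation number.

*Case $\nu\ge3$.* Necessarily $\delta\ge4$. By Lemma 3.1 we can solve (3.5) with $u_2u_1\in\mathcal C(a_1+1)$ and $u_\delta\cdots u_3\in\mathcal C(\nu-a_1-1)$. Then $x_3\cdots x_\delta$ is the required element.

*Case $\nu=2$.* Now $n_i=A_i+1$ for all $i$, so $a_1=1-\theta_1$. Put $\beta=1-\min(1,\sum_{i\ge3}a_i)$, so that $0\le\beta\le1-\theta_1$. We claim that there is $y\in\mathcal C(\beta)$ such that $\mathrm{sh}(\theta_1)y\in\mathcal C(1)$ and $\mathrm{sh}(1/\alpha_1)y$ is elliptic with rational translation number.

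If $\beta=0$, choose (3.3) to be $-R\sin\pi(t-1/\alpha_1)$ with $R$ large. This works because $1/\alpha_1<\theta_1<1$.

If $\beta>0$, then (3.3) is less than $-1$ exactly when
$$q>q(t):=\frac{1+\cos\pi\beta\cos\pi t}{\sin\pi t}.$$
This function decreases strictly on $(0,1-\beta]$ to the value $\sin\pi\beta$. So a suitable $q$ slightly below $q(1/\alpha_1)$ proves the claim.

Put $u_1=\mathrm{sh}(1-\theta_1)$, and use Lemma 3.1 to factor $zy^{-1}$ as $u_\delta\cdots u_3$. Then (3.5) defines $u_2=y\,\mathrm{sh}(\theta_1)\in\mathcal C(1)$. If $jm_1\equiv1\pmod{\alpha_1}$, then $x_1^jx_3\cdots x_\delta$ is the required element. ∎

Give $B$ a hyperbolic metric with geodesic boundary. Its cone point groups and boundary groups act faithfully on the fibre. So $S=\widetilde B/\mathcal K$ is a hyperbolic surface with no closed boundary component. It covers a compact orbifold and $\mathcal K\neq1$, so it has a shortest closed geodesic $c$. By the usual cut-and-paste argument, shortest closed geodesics are simple, and two distinct ones meet at most once.

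Suppose $c$ meets a distinct translate under $G_v/\mathcal K$. Then $S$ contains a one-holed torus. All but countably many points of the fibre have trivial stabilizer in $G_v/\mathcal K$. The leaves of $\mathcal F|_{N_v}$ through these points are copies of $S$ with trivial holonomy. So all but countably many leaves of $\mathcal F$ contain handles, and Lemma 3.3 applies.

Otherwise $c$ projects to a simple closed curve in the interior of $B$, or to an arc joining two cone points of order two. In the latter case take the boundary of a neighbourhood of the arc. We obtain a simple closed curve of infinite order in $G_v$ with a nonzero power in $\mathcal K$. The vertical torus over it is incompressible and foliated by circles, so Lemma 3.4 applies.

This proves (3)⇒(1).

## 4. Links of type (E) have no $C^3$ taut foliation

Assume type (E), and put $A=Z-E\ge0$. Then $(A,E_v)=2-\delta_v$ for every $v$. It follows that $A$ is positive on the core.

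At a node $v$ write $k=A_v$, $b=b_v$ and $\delta=\delta_v$, and let $A_i$ be the coefficients at its neighbours. Using (2.1) we have
$$\sum A_i=bk-\delta+2,\qquad k\omega_i-\alpha_iA_i=1\ \text{ for each leg}.\tag{4.1}$$
So $A_i/k$ and $\omega_i/\alpha_i$ are Farey neighbours. For integers $a$ and $0<j\le k$,
$$a/j<\omega_i/\alpha_i\ \Longrightarrow\ a/j\le A_i/k.\tag{4.2}$$

Call $v$ *dihedral* if $\delta=3$ and two legs have $\alpha_i=2$. Every other node has a hyperbolic base orbifold, and we call it *hyperbolic*.

Two dihedral pieces cannot be adjacent. Otherwise they would be the only pieces. Extending $A$ from the core by the value $A_v/2$ on the legs at $v$ would then give a nonzero cycle orthogonal to every $E_u$.

### 4.1. Arithmetic at a node

**Lemma 4.1.** *For $0<j<k$ we have $\sum_i\lfloor jA_i/k\rfloor\le bj-\delta+1$. Moreover $\gcd(A_i,k)=1$ for all $i$.*

*Proof.* As in [N2], let $x(j)$ be the least effective cycle with coefficient $j$ at $v$ and $(x(j),E_u)\le0$ for all $u\ne v$. Then $x(r+s)\le x(r)+x(s)$. One obtains $x(j+1)$ from $x(j)+E_v$ by successively adding curves with positive intersection, which does not increase $\chi$. In particular $\chi(x(1))\le1$.

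For $1\le j\le k$ we have $0<x(j)\le Z-E_v$. Therefore $\chi(x(j))\ge1$, and $(x(j),E_v)\ge1$ because $x(j)$ is not antinef. From
$$\chi(x(j+1))\le\chi(x(j))+1-(x(j),E_v)$$
we conclude that $(x(j),E_v)=1$ for $0<j<k$.

Put $l=Z-E_v-x(k)\ge0$. Then $l_v=0$, and $(l+K,E_u)\ge-(E_v,E_u)$ for $u\ne v$. Hence
$$2\chi(l)\le(l,E_v)=2-(x(k),E_v)\le1,$$
which forces $l=0$.

Let $f_i(j)$ be the coefficient of $x(j)$ at the $i$-th neighbour. We have shown that $f_i(k)=A_i+1$, and that $\sum_if_i(j)=bj+1$ for $0<j<k$. For $r,s\ge1$, the nonnegative integers $f_i(r)+f_i(s)-f_i(r+s)$ therefore have sum $1$ if $r+s<k$, and sum $0$ if $r+s=k$.

We prove $f_i(j)>jA_i/k$ for $0<j<k$ by induction on $j$. Write $k=qj+r$ with $0\le r<j$. If $r=0$, then $qf_i(j)\ge f_i(k)>A_i$. Otherwise
$$qf_i(j)\ge f_i(k-r)=A_i+1-f_i(r),\qquad f_i(j)\ge f_i(r)+f_i(j-r)-1.$$
Adding these gives $(q+1)f_i(j)\ge A_i+f_i(j-r)>(q+1)jA_i/k$.

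Summing $f_i(j)\ge\lfloor jA_i/k\rfloor+1$ over $i$ proves the first assertion.

Now add the inequalities for $j$ and $k-j$. The left side is $\sum A_i-\#\{i:k\nmid jA_i\}$, and the right side is $\sum A_i-\delta$. So $k\nmid jA_i$ for all $i$ and all $0<j<k$. ∎

### 4.2. Dynamics of one piece

Number the neighbours of $v$ cyclically as $0,\dots,n$, with $n=\delta-1$ and with $0$ in the core. Let $H_v$ act on $\mathbb R$ by increasing homeomorphisms, with $h=h_v=\mathrm{sh}(1)$. Write $\operatorname{rot}$ for translation number.

**Lemma 4.2.** *Suppose that $\operatorname{rot}x_i\le A_i/k$ for every core index $i\ne0$. Put $D=\{y:x_0^k(y)<y+A_0\}$.*

*(a) Every point of $D$ has trivial stabilizer in $H_v$.*

*(b) If $D\ne\emptyset$, then every point of $\mathbb R$ has cyclic stabilizer in $H_v$.*

*(c) $\operatorname{rot}x_0\ge A_0/k$.*

*Proof.* A *grid of size $j$* is a strictly increasing map $p:\mathbb Z\to\mathbb R$ with $p(m+j)=p(m)+1$.

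*Step 1: descent.* Consider any increasing homeomorphisms $x_0,\dots,x_n$ which commute with $h$, have product $h^b$, and satisfy bounds $\operatorname{rot}x_i\le R_i$. Suppose that a grid $p_0$ of size $j$ satisfies $x_0p_0(m)\le p_0(m+a_0)$, where $a_0\le jR_0$. For $i\ge1$ put
$$p_i=x_i^{-1}p_{i-1},\qquad F_i(m)=\max\{l:p_i(l)\le p_{i-1}(m)\}.$$
Then $p_n=h^{-b}x_0p_0$, and $x_ip_{i-1}(m)\ge p_{i-1}(F_i(m))$.

Suppose that every $F_i$ is a translation, $F_i(m)=m+a_i$. Then $a_i\le jR_i$ and $p_{i-1}(m)<p_i(m+a_i+1)$. Chaining these inequalities gives
$$\sum_{i=0}^na_i\ge bj-\delta+2.\tag{4.3}$$

Otherwise some $F_s$ is not bijective modulo $j$, and so has a cycle of length less than $j$. Then $r=\lim_N F_s^N(0)/(Nj)$ is at most $R_s$ and has denominator less than $j$.

For small $\varepsilon>0$, the point $p_{s-1}(m)+\varepsilon$ lies strictly between $p_s(F_s(m))$ and $p_s(F_s(m)+1)$. We can therefore change $x_s$ between the points of $p_s$ so that
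$$x_s(p_{s-1}(m)+\varepsilon)\le p_{s-1}(F_s(m))+\varepsilon.$$
Now $\operatorname{rot}x_s=r$. Redefine $x_0$ by the product relation. Its values on $p_0$ do not change, so all the bounds $R_i$ still hold.

A periodic orbit of $x_s$ is a grid of smaller size. Permute the indices cyclically so that $s$ comes first, and repeat. The process ends with integers $a_i\le j'R_i$ satisfying (4.3) for some positive $j'<j$.

*Step 2: interlacing.* Return to the given action, and let $y\in D$. Choose $t>0$ with $(x_0+t)^k(y)=y+A_0$. Since $\gcd(A_0,k)=1$, the orbit of $y$ under $x_0+t$ and $h$ is a grid $p_0$ of size $k$. It satisfies $x_0p_0(m)<p_0(m+A_0)$.

Replace each leg generator $x_i$ by $x_i-\varepsilon$, and redefine $x_0$ by the product relation. For small $\varepsilon$ the strict inequality persists. The leg generators now have translation numbers strictly below $\omega_i/\alpha_i$. Apply Step 1 with these numbers as the bounds for the legs, and with $R_i=A_i/k$ for the core indices.

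By (4.2) and Lemma 4.1, descent to $j'<k$ is impossible. So the $F_i$ are translations by integers $a_i\le A_i$, and (4.1) and (4.3) force $a_i=A_i$.

Let $\varepsilon\to0$, and put $c_i(m)=p_i\big(m+\sum_{l=1}^i(A_l+1)\big)$. For the original action we obtain
$$c_0(m)\le c_1(m)\le\dots\le c_n(m)<c_0(m+1),\qquad x_ic_i(m)=c_{i-1}(m+A_i+1)\quad(i\ge1).$$

*Step 3: ping-pong.* For $i\ge1$ define the open sets
$$U_0=\bigcup_m(c_n(m-1),c_0(m)),\quad U_i=\bigcup_m(c_{i-1}(m),c_i(m)),\quad V_i=\bigcup_m(c_i(m-1),c_{i-1}(m)).$$
Then $U_j\subset V_i$ for $j\neq i$. We claim that every nontrivial element of $\langle x_i\rangle\subset G_v$ maps $V_i$ into $U_i$.

Put $s_l(m)=x_i^lc_{i-1}(m-lA_i)$. Since $s_{-1}(m)=c_i(m-1)<s_0(m)$, this is strictly increasing in $l$. Also $x_i^lV_i=\bigcup_m(s_{l-1}(m),s_l(m))$.

For a leg, (4.1) gives $s_{\alpha_i-1}(m)=c_i(m)$, which proves the claim.

For a core index, suppose that $s_l(m)>c_i(m)=s_{-1}(m+1)$ for some $m$ and some $l\geq 1$. Apply $x_i,\dots,x_i^k$ and use $\gcd(A_i,k)=1$. This gives $s_{l+k}(m')>s_0(m'+1)$ for all $m'$, so $\operatorname{rot}x_i>A_i/k$, a contradiction. The claim follows for positive powers. For negative powers, $x_i^{-l}V_i$ is then an open set disjoint from $V_i$, so it also lies in $U_i$.

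The group $G_v$ is the free product of $\langle x_1\rangle,\dots,\langle x_n\rangle$. By the claim, each nontrivial element moves $U_0$ off itself. So the points of $\overline{U_0}$, which include $y$, have trivial stabilizer for the action of $G_v$ on $\mathbb R/\mathbb Z$. This proves (a).

For (b), we need only consider a point $y'$ whose orbit misses $\overline{U_0}$. Use the tree with vertices $\gamma\in G_v$ and cosets $\gamma\langle x_i\rangle$, $i\ge1$. Orient the edge between $\gamma$ and $\gamma\langle x_i\rangle$ away from $\gamma$ if $\gamma^{-1}y'\in U_i$, and towards $\gamma$ if $\gamma^{-1}y'\in V_i$.

Every edge is oriented, and every vertex has at most one outgoing edge. So all oriented paths lead to the same vertex or the same end. The stabilizer of $y'$ fixes this vertex or end. Vertex groups are cyclic and edge groups are trivial, so this stabilizer is cyclic.

If (c) failed, then $D=\mathbb R$. The nonabelian group $G_v$ would act freely on the circle, contradicting Hölder's theorem. ∎

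### 4.3. The leaf space

Suppose that $\mathcal F$ is a $C^3$ taut foliation of $M$. For a boundary torus $T$ of $N_v$ with basis $h_v,x_i$, put
$$g_{v,T}=h_v^{A_i}x_i^{-k}.$$
Let $v'=u_0,\dots,u_r=v$ be the chain between two nodes corresponding to $T$. The classes $h_{u_j}\in H_1(T)$ and the numbers $A_{u_j}$ satisfy the same three-term recurrence. So, in additive notation,
$$g_{v',T}=A_{u_{j+1}}h_{u_j}-A_{u_j}h_{u_{j+1}}=-g_{v,T}\qquad(0\le j<r).\tag{4.4}$$

If $\mathcal F$ is horizontal on $N_v$, the leaf space of its universal cover is a line on which $h_v$ acts freely. Let $\operatorname{rot}_v$ be translation number relative to $h_v$. Its kernels on the boundary tori are the boundary slopes.

We claim that $\mathcal F$ is horizontal on every $N_v$, and that $\operatorname{rot}_v(g_{v,T})\le0$ for every boundary torus $T$. We use induction on the number of nodes on the $v$-side of $T$.

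Let $T'$ be another boundary torus of $N_v$, shared with $N_{v'}$. By induction $\operatorname{rot}_{v'}(g_{v',T'})\le0$. By (4.4), $\operatorname{rot}_{v'}(h_{u_j})/A_{u_j}$ is nondecreasing along the chain. Hence $\operatorname{rot}_{v'}(h_v)>0$, and the slope on $T'$ is not the fibre of $N_v$. By (Q4), $\mathcal F$ is horizontal on $N_v$.

On $T'$ the function $\operatorname{rot}_v$ is a positive multiple of $\operatorname{rot}_{v'}$, so $\operatorname{rot}_v(g_{v,T'})\ge0$. This is the hypothesis of Lemma 4.2, and part (c) completes the induction.

Applying the claim on both sides of each torus gives $\operatorname{rot}_v(g_{v,T})=0$. So Lemma 4.2 applies at every node, with any core index as the index $0$.

In a lifted horizontal piece, each boundary plane meets each leaf in one line. Hence the leaf space of the universal cover of $M$ is $\mathbb R$, and $\pi=\pi_1M$ acts on it by $C^3$ diffeomorphisms. We orient it so that all fibres move points to the right.

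From now on, $v$ and $P$ denote vertices and edges of the Bass–Serre tree of the JSJ decomposition, with stabilizers $H_v$ and $T_P\cong\mathbb Z^2$. Each $g_{v,P}$ has fixed points, and its fixed set is invariant under $h_v$. For an edge $P$ with endpoints $v,v'$ put
$$D_{v,P}=\{y:g_{v,P}(y)>y\},\qquad \Omega_P=D_{v,P}\sqcup D_{v',P},\qquad W_v=\bigcup_{P\ni v}D_{v,P}.$$
By (4.4), $\Omega_P$ is the set of points moved by $g_{v,P}$. Its components are bounded.

At a hyperbolic vertex, the elements $g_{v,P}$ for different edges do not commute. A dihedral vertex has exactly two edges, and their elements are mutually inverse.

**Lemma 4.3.** *For each $v$, the sets $D_{v,P}$ are pairwise disjoint, and $W_v\ne\emptyset$.*

*Proof.* By Lemma 4.2(a), $H_v$ acts freely on $W_v$. Suppose that components of $D_{v,P}$ and $D_{v,P'}$ overlap, with $P\neq P'$. Their endpoints have nontrivial stabilizers, so the components coincide. By Hölder's theorem $g_{v,P}$ and $g_{v,P'}$ commute, so $v$ is dihedral. But mutually inverse maps cannot both move a point to the right. This proves disjointness.

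Suppose that all $g_{v,P}$ act trivially, and take a hyperbolic node. Its action factors through the group in (Q1), with $r_i=A_i/k$ for core indices and $r_i=\omega_i/\alpha_i$ for legs. By (4.1), $k(\sum r_i-b)=2-\delta+\sum1/\alpha_i<0$.

For $0<j<k$, (4.2) and Lemma 4.1 give $\sum\lceil jr_i\rceil\le bj+1$. For $j\ge k$, (4.1) gives
$$\lceil jr_i\rceil\le A_i+1+(j-k)r_i,$$
with strict inequality for core indices. Hence $\sum\lceil jr_i\rceil<bj+2$. By (Q1) the action of $H_v$ is trivial, which is false.

So some $W_v$ is nonempty. A point of $D_{v,P}$ lies in $D_{v',P'}$ for every other edge $P'=vv'$, by freeness and disjointness. Every $H_v$-orbit of edges at $v$ has at least two members. So $W_{v'}\neq\emptyset$ for all neighbours $v'$, and hence for all vertices. ∎

Given $y\in\mathbb R$, orient $P$ away from $v$ if $y\in D_{v,P}$. Leave $P$ unoriented if $y\notin\Omega_P$. If $y\in W_v$, then exactly one edge at $v$ points out and all the others point in. If $y\notin W_v$, call $v$ a *sink* of $y$. Both endpoints of an unoriented edge are sinks.

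**Lemma 4.4.** *The sinks of a point form a subtree with at most three vertices. It is empty if there is an infinite oriented path. The action of $\pi$ is minimal, and every $W_v$ is dense.*

*Proof.* No edge points away from a sink. Indeed, if an edge on a geodesic starting at the sink did so, then so would the preceding edge, and eventually the first one. This proves the second assertion. It also shows that all edges between two sinks are unoriented.

By Lemma 4.2(b), a hyperbolic vertex has at most one unoriented edge. Dihedral vertices have valency two and are not adjacent. This gives the bound of three.

If $y$ has a sink, its stabilizer in $\pi$ is therefore virtually cyclic, again by Lemma 4.2(b). If it has none, its stabilizer fixes an end and acts freely on vertices, so it is cyclic. Hence every leaf of $\mathcal F$ is a plane or an annulus. There is no compact leaf, and by (Q5) there is no exceptional minimal set. So the action is minimal.

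Suppose that $\mathbb R\setminus W_v$ has interior. By minimality, finitely many of its translates cover a fundamental interval for $h_v$. Then every point has a sink within a bounded distance of $v$. But for $P$ far from $v$, a point outside $\Omega_P$ has all its sinks near $P$. This is a contradiction. ∎

### 4.4. An invariant projective structure

Let $\mathcal S$ denote the Schwarzian derivative, and write
$$\gamma^*Q=(Q\circ\gamma)(\gamma')^2+\mathcal S\gamma .$$
For $g=g_{v,P}$ define, on $\Omega_P$,
$$Q_P^\pm=\lim_{n\to\pm\infty}\mathcal S(g^n),\qquad q_P=Q_P^+-Q_P^-=\sum_{n\in\mathbb Z}(\mathcal Sg\circ g^n)\,\big((g^n)'\big)^2.\tag{4.5}$$
Using the other endpoint of $P$ exchanges $Q_P^+$ and $Q_P^-$.

The iterates of a short interval $J\subset\Omega_P$ are disjoint and lie in a bounded interval. The usual distortion estimate gives $(g^n)'\le\mathrm{const}\cdot|g^nJ|$ on $J$. So (4.5) converges locally uniformly, and the limits are continuous.

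Since $(g^n)'\to0$, the chain rule gives $\gamma^*Q^\pm_{\gamma P}=Q_P^\pm$ for $\gamma\in\pi$. The same transformation rule holds under $C^3$ changes of coordinate. Thus the measures $\mu_P=|q_P|^{1/2}dy$ are equivariant and independent of the coordinate.

By (4.5), $\mu_P(\Omega_P/T_P)$ is at most the integral of $|\mathcal Sg|^{1/2}$ over a bounded interval. In particular it is finite.

**Lemma 4.5.** *For almost every $y\in W_v$,*
$$\sum_{P\ni v}q_P(y)=0,$$
*and the sum converges absolutely. For almost every $y\in W_v$ at which all these terms vanish, $Q_P^+(y)$ is independent of the edge $P\ni v$.*

*Proof.* Use a coordinate in which $h_v=\mathrm{sh}(1)$. By Lemma 4.3, the action of $H_v$ on $W_v$ has a measurable fundamental domain $\Phi$. It is the union of fundamental domains for $T_P$ in $D_{v,P}$, one for each orbit of edges at $v$. Then $\int_\Phi\sum_{\gamma\in G_v}\gamma'\le1$. So $\sum_\gamma\gamma'(y)^2<\infty$ for almost every $y\in W_v$.

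Fix such a point, and put $f(\gamma)=\mathcal S\gamma(y)$ for $\gamma\in G_v$. For each $s\in G_v$ the differences
$$f(s\gamma)-f(\gamma)=\mathcal Ss(\gamma y)\,\gamma'(y)^2$$
are absolutely summable over $\gamma$.

For any function $\phi$ on $G_v$ with this summability property, the map $s\mapsto\sum_\gamma(\phi(s\gamma)-\phi(\gamma))$ is a homomorphism $G_v\to\mathbb R$. It kills the leg generators, which have finite order. Evaluate it on $\prod x_i=1$, and telescope along cosets:
$$\sum_{i\text{ core}}\ \sum_{\langle x_i\rangle\gamma}\Big(\lim_{n\to\infty}\phi(x_i^n\gamma)-\lim_{n\to-\infty}\phi(x_i^n\gamma)\Big)=0.\tag{4.6}$$
If $P_i$ is the edge with group $\langle h_v,x_i\rangle$, the coset $\langle x_i\rangle\gamma$ corresponds to $P=\gamma^{-1}P_i$. For $\phi=f$ the two limits are $Q_P^-(y)$ and $Q_P^+(y)$. This proves the first assertion.

The edges at $v$ also correspond to the boundary lines of the universal cover $\widetilde B$ of the base orbifold. Join two given lines $P,P'$ by a properly embedded compact arc. It cuts $\widetilde B$ into two halves. Fix a base point $o$. Put $\phi(\gamma)=f(\gamma)$ if $\gamma^{-1}o$ lies in the first half, and $\phi(\gamma)=0$ otherwise.

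For each $s$, the arc separates $\gamma^{-1}o$ from $\gamma^{-1}s^{-1}o$ for only finitely many $\gamma$. So (4.6) applies to $\phi$. Every line other than $P,P'$ has both ends in the same half, and contributes zero when all the $q$'s vanish at $y$. The lines $P,P'$ pass between the halves in opposite directions. Thus (4.6) reads $Q_P^+(y)=Q_{P'}^+(y)$. ∎

**Lemma 4.6.** *Every $q_P$ vanishes identically.*

*Proof.* For $y\in W_v$ let $P(y)$ be the outgoing edge at $v$. By Lemma 4.5, almost everywhere
$$|q_{P(y)}(y)|^{1/2}\le\sum_{P\ni v,\ P\ne P(y)}|q_P(y)|^{1/2}.$$
Integrate over $\Phi$. With sums over the $H_v$-orbits of edges $P=vv'$, this gives
$$\sum_P\mu_P(D_{v,P}/T_P)\le\sum_P\mu_P\big((D_{v',P}\cap W_v)/T_P\big)\le\sum_P\mu_P(D_{v',P}/T_P).$$
Now sum over the nodes of $\Gamma$. The two outer totals are the same finite number, so equality holds throughout. Equality in $|\sum a_j|^{1/2}\le\sum|a_j|^{1/2}$ allows at most one nonzero term. We obtain two facts:

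(i) $q_P=0$ almost everywhere on $D_{v',P}\setminus W_v$.

(ii) For almost every $y\in W_v$, at most one incoming edge $P$ has $q_P(y)\ne0$, and then $|q_P(y)|=|q_{P(y)}(y)|$.

Suppose that $q_P$ is nowhere zero on an open interval $V$. Label the endpoints of $P$ so that $V\subset D_{v',P}$. By (i), $V$ meets a component $I$ of some $D_{v,P_1}$ with $P_1\ne P$.

We claim that $V\subset I$. Otherwise $V$ contains an endpoint $\xi$ of $I$. This point is fixed by $g_1=g_{v,P_1}$ but not by $g_{v,P}$. So $v$ is hyperbolic, and $g_1P\notin\{P,P_1\}$. Both $q_P$ and $q_{g_1P}$ are nonzero near $\xi$, and hence on an open subset of $I$. This contradicts (ii).

By (ii) and continuity, $|q_{P_1}|=|q_P|$ on $V$. We can therefore repeat the argument with $P_1$, and so on. Every point of $V$ has an infinite oriented path, and so has no sink.

But by minimality, $V$ contains a fixed point of some conjugate of $g_{v,P}$. Such a point has a sink, a contradiction. ∎

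Write $Q_P=Q_P^+=Q_P^-$. By Lemma 4.5 and continuity, the functions $Q_P$ for the edges at $v$ agree on the dense open set $W_v$. Following a path in the tree, any two functions $Q_P$ agree on a dense open set. Hence they agree wherever both are defined.

The sets $\Omega_P$ cover $\mathbb R$, since each point has only finitely many unoriented edges. We obtain a continuous function $Q$ on $\mathbb R$ with $\gamma^*Q=Q$ for all $\gamma\in\pi$.

The ratio of two independent solutions of $u''+\frac12Qu=0$ is a $C^3$ local diffeomorphism $\mathbb R\to\mathbb{RP}^1$ with Schwarzian derivative $Q$. Its lift identifies the leaf space with an interval in the universal cover of $\mathbb{RP}^1$. Since $Q$ is invariant, $\pi$ acts there through a homomorphism $\rho:\pi\to\mathbb G$.

Each $H_v$ is nonabelian and acts freely on the nonempty set $W_v$. So $\rho(H_v)$ is nonabelian. The centralizer of a noncentral element of $\mathbb G$ is abelian, so $\rho(h_v)$ is central for every $v$.

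For an edge $P=vv'$, the subgroup $\langle h_v,h_{v'}\rangle$ has finite index in $T_P$. So a positive power of $\rho(g_{v,P})$ is central. This power has a fixed point, so it is trivial. Hence every $g_{v,P}$ acts trivially, contradicting $W_v\ne\emptyset$.

Thus a link of type (E) has no $C^3$ taut foliation. This proves the Theorem. The Corollary follows, since these singularities are not rational and so their links have $C^0$ taut foliations [N1]. ∎
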